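# Maximum-norm best approximation by finite elements for fractional and classical convection–diffusion on Lipschitz polytopes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the standard Galerkin method on quasi-uniform meshes is quasi-optimal in the maximum norm on every Lipschitz polytope, in every dimension. The result covers all nondegenerate stable operators of order $\alpha\in(1,2)$, including one-sided Riemann–Liouville derivatives with convection, the symmetric stable operators of order $\alpha\le1$, and the Laplacian. There is no logarithmic factor, except for linear elements and the Laplacian, where one is necessary. We also prove a sharp shift theorem for nonsymmetric stable operators on Lipschitz domains, and the optimal $L^2$ rate of the Galerkin method for the one-dimensional Riemann–Liouville problem.

## 1. Introduction

### 1.1 Setting

Let $0<\alpha\le2$ and $s=\alpha/2$. For $\alpha=2$ let $L=-\Delta$. For $\alpha<2$ let
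$$
Lv(x)=\int\big(v(x)-v(x+y)+\mathbf 1_{\alpha>1}\,y\cdot\nabla v(x)\big)\,\nu(dy),\qquad \nu(dy)=\frac{dr}{r^{1+\alpha}}\,\mu(d\omega),\quad y=r\omega .
$$
Here $\mu$ is a finite nonnegative measure on $S^{d-1}$ whose support spans $\mathbb R^d$. If $\alpha\le1$, we assume that $\mu$ is even and take the principal value.

This class contains the fractional Laplacian. For $1<\alpha<2$, the operator $-L$ is an arbitrary nondegenerate mixture of directional Riemann–Liouville derivatives, such as $\partial_{x_1}^\alpha+\dots+\partial_{x_d}^\alpha$. The adjoint $L^*$ belongs to the same class.

The symbol $\psi$ of $L$ satisfies $\operatorname{Re}\psi(\xi)\simeq|\psi(\xi)|\simeq|\xi|^\alpha$. Put
$$
\theta=\sup_{\xi\ne0}|\arg\psi(\xi)|,\qquad \delta_*=\frac12-\frac\theta\pi .
$$
For symmetric $L$ we have $\theta=0$. For $1<\alpha<2$ we have $\psi(\xi)=-\Gamma(-\alpha)\int(-i\xi\cdot\omega)^\alpha\mu(d\omega)$, so $\theta\le(2-\alpha)\pi/2$ and $\delta_*\ge(\alpha-1)/2$.

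Let $\Omega\subset\mathbb R^d$ be a bounded Lipschitz domain. For $t\ge0$, let $\widetilde H^t(\Omega)$ consist of the functions in $H^t=H^t(\mathbb R^d)$ that vanish a.e. outside $\Omega$. Its dual is $H^{-t}(\Omega)$. Let
$$
\mathcal Bu=b\cdot\nabla u+qu,\qquad a(u,v)=\langle Lu,v\rangle,\qquad A(u,v)=a(u,v)+\langle\mathcal Bu,v\rangle ,
$$
where $b\in W^{1,\infty}$ and $q\in L^\infty$. If $\alpha\le1$ we take $b=0$ and $q=0$. As in [JLZ], we assume uniqueness:

**(U)** If $u\in\widetilde H^s(\Omega)$ and $A(u,\cdot)=0$ on $\widetilde H^s(\Omega)$, then $u=0$.

This holds, for example, if $q\ge\frac12\operatorname{div}b$.

When $\Omega$ is a polytope, we use conforming simplicial meshes whose elements have diameter at most $h\le1$ and contain a ball of radius $ch$. The space $V_h$ consists of the continuous piecewise polynomials of degree at most $k$, with $k\ge1$, that vanish on $\partial\Omega$. The Galerkin approximation $u_h\in V_h$ of $u$ is defined by
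$$
A(u-u_h,\chi)=0\qquad\text{for all }\chi\in V_h .
$$

### 1.2 Results

**Theorem 1.** Let $\Omega\subset\mathbb R^d$ be any Lipschitz polytope. There are $C,h_0>0$ such that, for $h\le h_0$ and $u\in\widetilde H^s(\Omega)\cap L^\infty$, the Galerkin approximation exists, is unique, and satisfies
$$
\|u-u_h\|_{L^\infty}\le C\ell_h\inf_{\chi\in V_h}\|u-\chi\|_{L^\infty},\qquad
\ell_h=\begin{cases}1+|\log h|,&(\alpha,k)=(2,1),\\ 1,&\text{otherwise.}\end{cases}
$$

The logarithm in the exceptional case cannot be removed [H]. As an example, take $(-\Delta)^su=f\in L^\infty$ with $0<s<1$ on a convex polytope. Then $u\in C^s(\mathbb R^d)$ by [RS], so the maximum error is $O(h^s)$.

**Theorem 2.** Let $1<\alpha\le2$, let $\Omega$ be a bounded Lipschitz domain, and let $0\le\delta<\delta_*$. Then
$$
L+\mathcal B:\widetilde H^{s+\delta}(\Omega)\to H^{\delta-s}(\Omega)
$$
is an isomorphism. For every admissible pair $(\alpha,\theta)$, this can fail at $\delta=\delta_*$.

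In particular, data in $L^2$ give solutions in $\widetilde H^{\alpha-1/2-\varepsilon}(\Omega)$. For $\alpha>3/2$ one may take $\delta=1-s$. Thus the Petrov–Galerkin formulation of [JLZ] on $\widetilde H^1\times\widetilde H^{\alpha-1}$ is well posed on every bounded Lipschitz domain.

**Theorem 3.** Let $\Omega=(0,1)$, $3/2<\alpha<2$ and $k=1$, and let $-L$ be the left Riemann–Liouville derivative. If $u\in\widetilde H^s(\Omega)$ solves $(L+\mathcal B)u=f\in L^2(\Omega)$, then for small $h$
$$
\|u-u_h\|_{L^2}\le Ch^{\alpha-1/2}\|f\|_{L^2}.
$$

This order is optimal, because it is the order of best approximation of the singular function $x^{\alpha-1}$.

### 1.3 Previous results

*Nonsymmetric problems.* Jin, Lazarov, Pasciak and Rundell [JLPR] proved the $L^2$ order $\alpha-1-\varepsilon$ for the one-dimensional Galerkin method and observed the order $\alpha-1/2$. Jin, Lazarov and Zhou [JLZ] reached $\alpha-1/2-\varepsilon$ with a special test space. They asked for an extension to higher dimensions, noting that the solution theory and sharp regularity were missing. Energy solutions in $\mathbb R^d$ are treated in [ER], and Hölder boundary regularity in $C^{1,\gamma}$ domains in [DRSV]. On Lipschitz domains, the shift $\delta<1/2$ is known for the Laplacian (see [Sav]) and for the fractional Laplacian [BN].

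*Maximum norm, $\alpha<2$.* The best result I know is that of Li and Wu [LW]. It concerns the fractional Laplacian with $\alpha\le1$ and linear elements, on domains with a uniform exterior ball condition; the mesh need not fit the domain. Their stability constant is $O(|\log h|)$ for $\alpha<1$ and $O(|\log h|^{d+2})$ for $\alpha=1$. They leave $\alpha>1$ open.

*Maximum norm, $\alpha=2$.* Stability is known on polygons [S2], smooth domains [SW] and convex polyhedra [LV, LL]. On nonconvex polyhedra it is known for linear elements on non-obtuse meshes [GQ]. The general nonconvex case is recorded as open in [Li], and I know of no later solution. Theorem 1 settles it for Lipschitz polytopes.

Graded meshes and Caputo derivatives are not treated here.

### 1.4 Method and conventions

Pointwise bounds for derivatives of Green's functions are not available in this generality. We use two other facts.

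1. A discrete function with small residual is almost invariant under the continuous Dirichlet semigroup at every scale $r\gg h$. The errors are summable over geometric scales (Sections 5 and 6). This follows the philosophy of Avellaneda and Lin [AL].
2. If a Green potential is extended by zero, then $L^*$ applied to it is a measure on $\mathbb R^d$ of controlled mass, whatever the domain (Lemma 3.2).

The local energy argument goes back to Nitsche and Schatz [NS]; see [BLN] for the fractional Laplacian. Estimating the operator applied to a discrete dual function in $L^1$ is also classical [SW, LV, LW].

Functions are real and are extended by zero. We write $\|\cdot\|_p$, $\|\cdot\|_{\mathcal M}$ and $[\cdot]_\sigma$ for the $L^p$ norm, the total variation norm and the Hölder seminorm on $\mathbb R^d$. Constants in $\lesssim$ never depend on $h$, on the functions being estimated, or on the scale parameters $r,t,m,n$. Since $\Omega$ is bounded and Lipschitz,
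$$
B_r(z)\setminus\Omega\ \text{ contains a ball of radius } cr\qquad(z\notin\Omega,\ r>0).\tag{1.1}
$$

## 2. The shift theorem

The first lemma combines Savaré's use of translations [Sav] with the idea, used in [JLZ], of testing with a fractional derivative of the solution.

**Lemma 2.1.** Let $D$ be $\mathbb R^d$ or a rotated Lipschitz epigraph. Let $0<\delta<\delta_*$ and $\delta\le s$. Suppose that $u\in\widetilde H^s(D)$ and
$$
|(u,z)+a(u,z)|\le M\|z\|_{H^{s-\delta}}\qquad\text{for all }z\in\widetilde H^s(D).
$$
Then $\|u\|_{H^{s+\delta}}\lesssim M$. The constant depends on $D$ only through its Lipschitz constant.

*Proof.* Let $e$ be a unit vector with $D+te\subset D$ for $t\ge0$. Consider the Grünwald–Letnikov difference
$$
z=\varepsilon^{-2\delta}\sum_{j\ge0}(-1)^j\binom{2\delta}{j}u(\cdot-j\varepsilon e).
$$
Its coefficients are absolutely summable, so $z\in\widetilde H^s(D)$. Moreover $\hat z=\tau_\varepsilon\hat u$, where
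$$
\tau_\varepsilon(\xi)=\Big(\frac{1-\exp(-i\varepsilon e\cdot\xi)}{\varepsilon}\Big)^{2\delta},\qquad|\arg\tau_\varepsilon|\le\pi\delta,\qquad|\tau_\varepsilon|\le|\xi|^{2\delta}.
$$
Put $I_\varepsilon=\int(1+|\xi|^2)^s|\tau_\varepsilon||\hat u|^2$, which is finite. Since $\theta+\pi\delta<\pi/2$,
$$
I_\varepsilon\lesssim\operatorname{Re}\int(1+\psi)\overline{\tau_\varepsilon}\,|\hat u|^2=(u,z)+a(u,z)\le M\|z\|_{H^{s-\delta}}\le MI_\varepsilon^{1/2}.
$$
Fatou's lemma gives $\int(1+|\xi|^2)^s|e\cdot\xi|^{2\delta}|\hat u|^2\lesssim M^2$. Now sum over $d$ linearly independent admissible directions $e$. ∎

Fix $\eta\in C_c^\infty$ whose translates $\eta_j=\eta(\cdot-j)$, $j\in\mathbb Z^d$, sum to one. Write $[L,\zeta]v=L(\zeta v)-\zeta Lv$.

**Lemma 2.2.** For $\zeta\in C_c^\infty$, the operator $[L,\zeta]:H^s\to L^2$ is bounded. There is also a summable sequence $(\kappa_j)$ such that, for compactly supported $v\in H^s$ and $i\in\mathbb Z^d$,
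$$
\|[L,\zeta(\cdot-i)]v\|_2\le\sum_j\kappa_{j-i}\|\eta_jv\|_{H^s}.
$$

*Proof.* The case $\alpha=2$ is clear. Otherwise write $L=L_0+c+c'\cdot\nabla-\mathcal J$, where
$$
L_0v=\int_{|y|\le1}\big(v-v(\cdot+y)+y\cdot\nabla v\big)\nu(dy),\qquad\mathcal Jv=\int_{|y|>1}v(\cdot+y)\,\nu(dy).
$$
The last three terms of $L$ have commutators bounded on $L^2$. For the first,
$$
[L_0,\zeta]v=vL_0\zeta-\int_{|y|\le1}\big(\zeta(\cdot+y)-\zeta\big)\big(v(\cdot+y)-v\big)\nu(dy).
$$
Boundedness follows from Cauchy–Schwarz and the identity $\int\|v(\cdot+y)-v\|_2^2\,\nu(dy)=2\int\operatorname{Re}\psi\,|\hat v|^2$.

For the second claim we may take $i=0$. If $|j|$ is large, then $[L,\zeta](\eta_jv)=\zeta\mathcal J(\eta_jv)$. Its $L^2$ norm is at most $C\nu(B_C(j))\|\eta_jv\|_2$, and these coefficients are summable. ∎

Suppose that $u\in\widetilde H^s(\Omega)$ solves $(1+L)u=f$ in $\Omega$, and that $\Omega$ coincides with $D$ near $\operatorname{supp}\zeta$. Then
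$$
(\zeta u,z)+a(\zeta u,z)=\langle f,\zeta z\rangle+([L,\zeta]u,z)\qquad\text{for }z\in\widetilde H^s(D).\tag{2.1}
$$

*Proof of Theorem 2.* For $\mathcal B=0$ and $\delta=0$, use the Lax–Milgram lemma. For $\mathcal B=0$ and $\delta>0$, use (2.1), the two lemmas and a finite partition of unity.

The operator $\mathcal B$ maps $H^{s+\delta}$ boundedly into $H^{\min(s+\delta-1,0)}$, and this exponent exceeds $\delta-s$. Hence $\mathcal B$ is a compact perturbation. By (U) and the Fredholm alternative, $L+\mathcal B$ is an isomorphism.

For sharpness take $\Omega=(0,1)$ and $\mathcal B=0$. Every $\theta\in[0,(2-\alpha)\pi/2]$ occurs in one dimension. Up to reflection, $L$ maps $x_+^{s-\theta/\pi}(1-x)_+^{s+\theta/\pi}$ to a constant on $(0,1)$; see [EHR] for $\alpha<2$. This function is not in $H^{s+\delta_*}(\mathbb R)$. ∎

## 3. The Dirichlet semigroup

The operator $-L$ generates a strictly stable Lévy process $X_t$, with density $p_t=t^{-d/\alpha}p_1(t^{-1/\alpha}\cdot)$. Put $P_tf(x)=\mathbb Ef(x+X_t)$. We use three standard facts; see [Sat] for background.

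- $\mathbb E\sup_{t\le1}|X_t|^\beta<\infty$ for $0<\beta<\alpha$.
- All derivatives of $p_1$ are integrable. Hence $\|D^jP_t\|_{L^p\to L^p}\lesssim t^{-j/\alpha}$ for $1\le p\le\infty$.
- The law of $X_1$ has full support.

For $\alpha<2$, the second fact holds because the compensated small jumps have a Schwartz density.

For the third, separate the jumps at size $\varepsilon$. The compensated small jumps tend to zero in probability. The support of the sum of the large jumps comes within $d\varepsilon$ of every point of the convex cone generated by $\operatorname{supp}\mu$. If $\mu$ is even, this cone is $\mathbb R^d$ and there is no drift. Otherwise the drift is $-\varepsilon^{1-\alpha}\bar\omega/(\alpha-1)$, where $\bar\omega=\int\omega\,d\mu$ is interior to the cone. The translated cones therefore exhaust $\mathbb R^d$ as $\varepsilon\to0$.

Let $\tau_x=\inf\{t\ge0:x+X_t\notin\Omega\}$ and
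$$
T_tf(x)=\mathbb E[f(x+X_t);\ t<\tau_x].
$$
This is the $L^2(\Omega)$ semigroup associated with the form $a$ on $\widetilde H^s(\Omega)$ [O, §3.5]. It is positivity preserving, and
$$
|T_tf|\le P_t|f|,\qquad|T_t^*f|\le P_t^*|f| .
$$
In particular there is $t_*$ such that $\|T_t\|_{L^\infty\to L^\infty}\le|\Omega|\|p_t\|_\infty\le\frac12$ for $t\ge t_*$.

**Lemma 3.1.** There is $\sigma\in(0,\min(1,\alpha))$ such that $[T_tf]_\sigma\lesssim t^{-\sigma/\alpha}\|f\|_\infty$ for all $t>0$.

*Proof.* Let $\varrho(x)=\operatorname{dist}(x,\Omega^c)$. By (1.1), scaling and full support, there is $c_0>0$ such that
$$
\mathbb P(x+X_{\varrho(x)^\alpha}\notin\Omega)\ge c_0\qquad(x\in\Omega).
$$
Choose $0<\beta<\min(1,\alpha)$ with $\mathbb E(1+|X_1|)^\beta\le1+c_0/2$. Since $\varrho$ is 1-Lipschitz and vanishes outside $\Omega$,
$$
\mathbb E\,\varrho(x+X_{\varrho(x)^\alpha})^\beta\le(1-c_0/2)\varrho(x)^\beta .
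$$
Define stopping times by $S_0=0$ and $S_{n+1}=S_n+\varrho(x+X_{S_n})^\alpha$. By the strong Markov property, almost surely $x+X_{S_n}\notin\Omega$ for some $n$, and
$$
\mathbb E\,\tau_x^{\beta/\alpha}\le\sum_n\mathbb E\,\varrho(x+X_{S_n})^\beta\lesssim\varrho(x)^\beta .
$$
With $r=t^{1/\alpha}$, it follows that $\mathbb P(\tau_x>t)\lesssim(\varrho(x)/r)^\beta$.

Let $\|f\|_\infty=1$ and $|x-y|=\kappa^3r$. We may assume $\kappa\le1$. If $\min(\varrho(x),\varrho(y))\le\kappa r$, then both $|T_tf(x)|$ and $|T_tf(y)|$ are $O(\kappa^\beta)$.

Otherwise put $t'=(\kappa^2r)^\alpha$ and $F=T_{t-t'}f$. At both $x$ and $y$,
$$
|T_{t'}F-P_{t'}F|\le\mathbb P\Big(\sup_{\tau\le t'}|X_\tau|\ge\kappa r\Big)\lesssim\kappa^\beta .
$$
Also $|P_{t'}F(x)-P_{t'}F(y)|\lesssim\kappa$. The claim follows with $\sigma=\beta/3$. ∎

The next lemma is a semigroup form of the fact that harmonic measure has mass at most one.

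**Lemma 3.2.** Let $f\in L^2(\Omega)$, $0<t\le\infty$ and $g=\int_0^tT_\tau^*f\,d\tau$. Then $g\in\widetilde H^s(\Omega)$, and, with $T_\infty=0$,
$$
a(v,g)=(v-T_tv,f)\qquad\text{for }v\in\widetilde H^s(\Omega).
$$
Moreover, for every $\tau>0$,
$$
\|g\|_1\le t\|f\|_1,\qquad\|g-P_\tau^*g\|_1\le2\tau\|f\|_1,\qquad\|L^*g\|_{\mathcal M}\le2\|f\|_1 .
$$

*Proof.* Only the last two bounds need proof, and we may assume $f\ge0$. Then $g\ge0$, and on all of $\mathbb R^d$
$$
g-P^*_\tau g\le g-T_\tau^*g\le\int_0^\tau T^*_{\tau'}f\,d\tau' .
$$
The left side has integral zero, and its positive part has integral at most $\tau\|f\|_1$. This gives the second bound. Dividing by $\tau$ and letting $\tau\to0$ gives the third. ∎

## 4. Finite element preliminaries

Fix $\sigma$ from Lemma 3.1 and put $|v|_h=h^\sigma[v]_\sigma$. Let $I_h$ be Lagrange interpolation. For $\chi\in V_h$, and for $z\in C^\sigma(\mathbb R^d)$ vanishing outside $\Omega$, the usual scaling arguments give
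$$
|\chi|_h\lesssim\|\chi\|_\infty,\qquad\|z-I_hz\|_\infty+|I_hz|_h\lesssim|z|_h.\tag{4.1}
$$
For Lipschitz $\zeta$ and each element $K$, the function $y=\zeta\chi-I_h(\zeta\chi)$ satisfies
$$
h^{-1}\|y\|_{L^2(K)}+\|\nabla y\|_{L^2(K)}\lesssim\|\nabla\zeta\|_\infty\|\chi\|_{L^2(K)}.\tag{4.2}
$$
To see this, subtract from $\zeta$ its value at a point of $K$ and use inverse estimates.

Define a Clément-type projection $\Pi$ onto $V_h$ as follows. At an interior node, $\Pi z$ takes the value of the $L^2(K)$ projection of $z$ onto polynomials of degree at most $k$, for one chosen element $K$ containing the node. At boundary nodes it is zero. This operator is local and $L^p$-stable.

**Lemma 4.1.** Let $p\in\{1,2\}$, let $z\in L^p$ vanish outside $\Omega$, and let $w\in W^{k+1,p}(\mathbb R^d)$. Then $e=w-\Pi z$ satisfies
$$
\|e\|_p+h\|\nabla e\|_p\lesssim\|w-z\|_p+h^{k+1}\|D^{k+1}w\|_p .
$$
If $p=1$, the same bound holds for $h^2\|D^2e\|_{\mathcal M}$.

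*Proof.* Cover $\mathbb R^d$ by balls $B$ of radius $h$ whose concentric enlargements $4B$ have bounded overlap. Let $w_0$ be a Bramble–Hilbert polynomial of degree at most $k$ for $w$ on $4B$. It suffices to bound the stated norms of $\Pi z-w_0$ on $B$ by $C\|z-w_0\|_{L^p(4B)}$.

If the closure of $3B$ lies in $\Omega$, then $\Pi z-w_0=\Pi(z-w_0)$ on the elements meeting $B$. The bound follows from local stability and inverse estimates. These also control the gradient jumps across faces, which form the singular part of $D^2\Pi z$.

Otherwise, by (1.1), $z$ vanishes on a ball of radius $ch$ inside $4B$. Equivalence of norms on polynomials gives
$$
\|w_0\|_{L^p(4B)}+\|z\|_{L^p(4B)}\lesssim\|z-w_0\|_{L^p(4B)}.
$$
Now estimate $\Pi z$ and $w_0$ separately. ∎

Taking $p=2$ and $\hat w=\mathbf 1_{|\xi|\le1/h}\hat z$, we obtain
$$
\|z-\Pi z\|_{H^s}\lesssim h^\delta\|z\|_{H^{s+\delta}}\qquad(z\in\widetilde H^{s+\delta}(\Omega),\ 0\le\delta\le1).\tag{4.3}
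$$
The constants in (4.2) and (4.3) are unchanged if the domain and mesh are dilated, provided the mesh size stays at most one.

Splitting $\nu$ at $|y|=h$, and using $\|\nabla z\|_1\lesssim h^{-1}\|z\|_1+h\|D^2z\|_{\mathcal M}$, gives
$$
\|L^*z\|_{\mathcal M}\lesssim h^{-\alpha}\big(\|z\|_1+h^2\|D^2z\|_{\mathcal M}\big).\tag{4.4}
$$
For $\alpha=2$ this is trivial. By Lemma 4.1 with $w=0$, it follows that $\|L^*\chi\|_{\mathcal M}\lesssim h^{-\alpha}\|\chi\|_1$ for $\chi\in V_h$.

For $v,z\in H^s$ with $v$ compactly supported, we have
$$
|a(v,z)|\le\|v\|_\infty\|L^*z\|_{\mathcal M},\qquad|a(v,z)|\lesssim|v|_h\big(\|L^*z\|_{\mathcal M}+h^{-\alpha}\|z\|_1\big).\tag{4.5}
$$
The first bound follows by mollifying $v$. For the second, let $\tilde v$ be a mollification of $v$ at scale $h$. Then $\|v-\tilde v\|_\infty\lesssim|v|_h$, and splitting $\nu$ as before gives $\|L\tilde v\|_\infty\lesssim h^{-\alpha}|v|_h$.

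We measure the residual of $v\in V_h$ in two ways:
$$
\Phi(v)=h^\alpha\sup_{0\ne\chi\in V_h}\frac{|a(v,\chi)|}{\|\chi\|_1},\qquad U(v)=\sup_{0\ne\chi\in V_h}\frac{|a(v,\chi)|}{\|L^*\chi\|_{\mathcal M}}.
$$
The preceding estimates give
$$
\Phi(v)\lesssim U(v),\qquad\Phi(v)\lesssim|v|_h.\tag{4.6}
$$

## 5. Comparison at one scale

Define the uniformly local norm
$$
N_r(v)=\sup_xr^{-d/2}\|v\|_{L^2(B_r(x))}.
$$
Domination by $P_t$ gives
$$
N_r(T_tv)\le N_r(v),\qquad\|T_{r^\alpha}v\|_\infty\lesssim N_r(v).\tag{5.1}
$$
The second bound holds because the suprema of $p_1$ over the unit lattice cubes are summable, by Sobolev embedding.

From now on fix $\delta\in(0,\delta_*)$ with $\delta\le s$.

**Proposition 5.1.** There is $r_*>0$ such that, for $h\le r\le r_*$ and $v\in V_h$,
$$
N_r(v-T_{r^\alpha}v)\lesssim(h/r)^\delta N_r(v)+(r/h)^\alpha\Phi(v).
$$

*Proof.* Dilate so that $r=1$, and keep the notation $\Omega,h,v$. The quantity $\Phi$ is invariant under dilation. If $r_*$ is small, then near each $\operatorname{supp}\eta_j$ meeting it, the dilated domain coincides with $\mathbb R^d$ or with a rotated epigraph of uniformly bounded Lipschitz constant. Put
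$$
N=N_1(v),\qquad F=h^{-\alpha}\Phi(v),\qquad E=\sup_j\|\eta_jv\|_{H^s}<\infty .
$$
If $z\in H^s$ is supported in a ball $B_C(j)$ of fixed radius, then
$$
|a(v,z)|\lesssim E\|z\|_{H^s}.\tag{5.2}
$$
Indeed, take a cutoff $\zeta$ equal to one on that ball. Then $a(v,z)=a(\zeta v,z)-([L,\zeta]v,z)$, and Lemma 2.2 applies.

*Step 1: local energy.* Let $\chi=I_h(\eta_j^2v)$. By (4.2), $\|\chi\|_1+\|\eta_j^2v-\chi\|_{H^s}\lesssim N$. Therefore
$$
a(\eta_jv,\eta_jv)=a(v,\chi)+a(v,\eta_j^2v-\chi)+([L,\eta_j]v,\eta_jv)\lesssim FN+EN .
$$
It follows that $E^2\lesssim N^2+FN+EN$, so $E\lesssim N+F$.

*Step 2: summable regularity of the dual solution.* Let $S=\int_0^\infty e^{-t}T_t\,dt$. Take $\varphi$ supported in a unit ball with $\|\varphi\|_2=1$, and put $g=S^*\varphi$. Then $(1+L^*)g=\varphi$ in $\Omega$.

The function $|g|$ is bounded by the convolution of $|\varphi|$ with a probability measure. Hence $\sum_j\|\eta_jg\|_2\lesssim1$. Apply (2.1) and Lemmas 2.1 and 2.2, for $L^*$, to each $\eta_jg$. Summing over $j$ gives
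$$
\sum_j\|\eta_jg\|_{H^{s+\delta}}\lesssim1+\sum_j\|\eta_jg\|_{H^s}.
$$
These sums have finitely many nonzero terms. Using $\|z\|_{H^s}\le\varepsilon\|z\|_{H^{s+\delta}}+C_\varepsilon\|z\|_2$, we conclude that
$$
\sum_j\|\eta_jg\|_{H^{s+\delta}}\lesssim1 .
$$

*Step 3: duality.* Put $w=v-Sv$. Then
$$
(w,\varphi)=a(v,g)=\sum_ja\big(v,\eta_jg-\Pi(\eta_jg)\big)+\sum_ja\big(v,\Pi(\eta_jg)\big).
$$
By (5.2), (4.3) and Step 2, the first sum is $O(h^\delta E)$. The second is $O(F)$. Thus $N_1(w)\lesssim h^\delta N+F$.

Finally, $LSv=w$ in $\Omega$, so
$$
v-T_1v=w-T_1w+\int_0^1T_tw\,dt .
$$
By (5.1), $N_1(v-T_1v)\le3N_1(w)$. ∎

## 6. Maximum-norm stability

Put
$$
t_n=2^nh^\alpha,\qquad r_n=t_n^{1/\alpha},\qquad Q_n=T_{t_n},\qquad\gamma=\min(\delta,\sigma)/\alpha<1,
$$
and fix an integer $J\ge2/\gamma$. Then $Q_{n+1}=Q_n^2$. By Lemma 3.1,
$$
|Q_nf|_h\lesssim2^{-\gamma n}\|f\|_\infty.\tag{6.1}
$$

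**Proposition 6.1.** There is $n_0$ such that, whenever $n\ge n_0$ and $r_{Jn}\le r_*$, every $v\in V_h$ satisfies
$$
|v|_h\lesssim2^{-\gamma n}\|v\|_\infty+2^{Jn}\Phi(v).
$$

*Proof.* We consider only indices $j$ with $r_j\le r_*$. Apply Proposition 5.1 with $r=r_j$, and use $N_{r_j}(v)\le N_{r_j}(v-Q_jv)+C\|Q_jv\|_\infty$. If $n_0$ is large and $j\ge n_0$, absorption gives
$$
N_{r_j}(v-Q_jv)\lesssim2^{-\gamma j}\|Q_jv\|_\infty+2^j\Phi(v).\tag{6.2}
$$
By (5.1),
$$
\|Q_jv-Q_{j+1}v\|_\infty=\|Q_j(v-Q_jv)\|_\infty\le C_1\big(2^{-\gamma j}\|Q_jv\|_\infty+2^j\Phi(v)\big).\tag{6.3}
$$
Increase $n_0$ so that $C_12^{-\gamma n_0}\le1/2$. Then
$$
\|Q_jv\|_\infty\le(1-C_12^{-\gamma j})^{-1}\big(\|Q_{j+1}v\|_\infty+C_12^j\Phi(v)\big),
$$
and the infinite product of the prefactors converges. An inverse estimate and (6.2) give
$$
\|v\|_\infty\lesssim N_{r_{n_0}}(v)\lesssim\|Q_{n_0}v\|_\infty+\Phi(v).
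$$
Iterating from $n_0$ to $n$, we obtain, uniformly in $n$,
$$
\|v\|_\infty\lesssim\|Q_nv\|_\infty+2^n\Phi(v)\qquad\text{for all }v\in V_h.\tag{6.4}
$$

Now let $m=Jn$ and $\chi=I_hQ_mv$. By (6.1), (4.1) and (4.6),
$$
\|\chi-Q_mv\|_\infty+|\chi|_h+\Phi(\chi)\lesssim2^{-\gamma m}\|v\|_\infty .
$$
Next,
$$
Q_n(v-Q_mv)=(Q_nv-Q_mv)+T_{t_m-t_n}Q_n(v-Q_nv).
$$
Summing (6.3) for the first term and using it once for the second, we get
$$
\|Q_n(v-Q_mv)\|_\infty\lesssim2^{-\gamma n}\|v\|_\infty+2^m\Phi(v).
$$
Apply (6.4) to $v-\chi$. This gives
$$
\|v-\chi\|_\infty\lesssim(2^{-\gamma n}+2^{n-\gamma m})\|v\|_\infty+2^m\Phi(v).
$$
Since $\gamma m\ge2n$ and $|v|_h\le|\chi|_h+C\|v-\chi\|_\infty$, the result follows. ∎

**Proposition 6.2.** Put $\lambda_n=n+1$ if $(\alpha,k)=(2,1)$, and $\lambda_n=1$ otherwise. For all $n\ge0$ and $v\in V_h$,
$$
\|v-Q_nv\|_\infty\lesssim\lambda_n\big(U(v)+|v|_h\big).
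$$

*Proof.* Take $f\in L^2(\Omega)$ with $\|f\|_1=1$. Let $g=\int_0^{t_n}T_\tau^*f\,d\tau$ and $w=P^*_{t_0}g$. By Lemma 3.2,
$$
\|w-g\|_1\le2h^\alpha,\qquad\|L^*w\|_{\mathcal M}\le\|L^*g\|_{\mathcal M}\le2 .
$$
The telescoping identity
$$
w=P^*_{t_n}g+\sum_{j=0}^{n-1}P^*_{t_j}(g-P^*_{t_j}g)
$$
and Lemma 3.2 give
$$
h^{k+1}\|D^{k+1}w\|_1\lesssim h^\alpha\sum_{j=0}^n2^{j(1-(k+1)/\alpha)}\lesssim\lambda_nh^\alpha .
$$
This sum is the only source of a logarithm. It is bounded in $n$ unless $k+1=\alpha$.

By Lemma 4.1 and (4.4),
$$
h^{-\alpha}\|w-\Pi g\|_1+\|L^*(w-\Pi g)\|_{\mathcal M}\lesssim\lambda_n .
$$
Consequently
$$
\|L^*\Pi g\|_{\mathcal M}+\|L^*(g-\Pi g)\|_{\mathcal M}+h^{-\alpha}\|g-\Pi g\|_1\lesssim\lambda_n .
$$
The definition of $U$ and (4.5) now give
$$
|(v-Q_nv,f)|=|a(v,\Pi g)+a(v,g-\Pi g)|\lesssim\lambda_n\big(U(v)+|v|_h\big).
$$
Take the supremum over $f$. ∎

**Proposition 6.3.** For small $h$, every $v\in V_h$ satisfies $\|v\|_\infty\lesssim\ell_hU(v)$.

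*Proof.* Put $W=U(v)+|v|_h$. By (6.1) and Proposition 6.2, for $m\ge1$,
$$
|Q_mv|_h\le\sum_{j\ge m}|Q_j(v-Q_jv)|_h\lesssim m2^{-\gamma m}W .
$$
Hence $\chi=I_hQ_mv$ satisfies
$$
|\chi|_h+\Phi(\chi)\lesssim m2^{-\gamma m}W,\qquad\|v-\chi\|_\infty\lesssim mW .
$$
Take $m=J^2n$ and apply Proposition 6.1 to $v-\chi$. Since $\gamma m\ge2Jn$, we find
$$
|v|_h\lesssim m2^{-\gamma n}W+2^{Jn}\big(U(v)+m2^{-\gamma m}W\big)\lesssim n2^{-\gamma n}W+2^{Jn}U(v).
$$
Fix $n\ge n_0$, independent of $h$, so large that the first term can be absorbed. For small $h$ the condition $r_{Jn}\le r_*$ holds, and we obtain $W\lesssim U(v)$.

Finally choose $j$ with $t_*\le t_j\le2t_*$. Then $\|Q_jv\|_\infty\le\frac12\|v\|_\infty$ and $\lambda_j\lesssim\ell_h$. By Proposition 6.2,
$$
\|v\|_\infty\le2\|v-Q_jv\|_\infty\lesssim\ell_hU(v).\qquad∎
$$

Let $R_h$ be the Galerkin projection for the form $a$. By (4.5), $U(R_hu)\le\|u\|_\infty$. Thus
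$$
\|R_hu\|_\infty\lesssim\ell_h\|u\|_\infty.\tag{6.5}
$$
Applying this to $u-\chi$ proves Theorem 1 when $\mathcal B=0$.

## 7. Convection and potential terms

Let $\alpha>1$. Let $G:H^{-s}(\Omega)\to\widetilde H^s(\Omega)$ be the inverse of $L$, and put $\mathcal K=G\mathcal B$. This operator is compact on $\widetilde H^s(\Omega)$.

**Lemma 7.1.** With $\sigma'=\sigma(1-1/\alpha)$,
$$
\|\mathcal Kz\|_{C^{\sigma'}(\mathbb R^d)}\lesssim\|z\|_\infty\qquad\text{for }z\in\widetilde H^s(\Omega)\cap L^\infty .
$$

*Proof.* On bounded functions, $G=\int_0^\infty T_t\,dt$. Lemma 3.1 and the exponential decay of $T_t$ give $[GF]_\sigma\lesssim\|F\|_\infty$.

Let $0<|y|\le1$, and let $f_0\in C_c^\infty(\mathbb R^d)$ with $\|f_0\|_1=1$. Put $f=f_0(\cdot-y)-f_0$ and $g=G^*(f|_\Omega)$. By duality, $\|g\|_1\lesssim|y|^\sigma$. From
$$
g=P_t^*g+\sum_{j\ge1}P^*_{2^{-j}t}(g-P^*_{2^{-j}t}g)
$$
and Lemma 3.2, we get $\|\nabla g\|_1\lesssim t^{-1/\alpha}|y|^\sigma+t^{1-1/\alpha}$. Choosing $t=|y|^\sigma$ gives $\|g\|_{W^{1,1}}\lesssim|y|^{\sigma'}$. Integration by parts then yields
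$$
|(\mathcal Kz,f)|=|\langle\mathcal Bz,g\rangle|\lesssim|y|^{\sigma'}\|z\|_\infty .
$$
Take the supremum over $f_0$, and use that $\mathcal Kz$ vanishes outside the bounded set $\Omega$. ∎

*Proof of Theorem 1.* By Lemma 7.1, $\mathcal K$ is compact on $Z=C_0(\Omega)\cap\widetilde H^s(\Omega)$ and extends to a compact operator on $C_0(\Omega)$. By (U), $I+\mathcal K$ is injective on $Z$, hence maps $Z$ onto $Z$. Its range on $C_0(\Omega)$ is therefore dense, and it is also closed. By the Fredholm alternative, $I+\mathcal K$ is invertible on $C_0(\Omega)$.

The Galerkin equations say that $u_h+R_h\mathcal Ku_h=R_h(u+\mathcal Ku)$. Equivalently,
$$
(I+\mathcal K)u_h=R_h(u+\mathcal Ku)+(I-R_h)(I-I_h)\mathcal Ku_h .
$$
By (6.5) and Lemma 7.1,
$$
\|u_h\|_\infty\lesssim\ell_h\|u\|_\infty+\ell_hh^{\sigma'}\|u_h\|_\infty .
$$
For small $h$ the last term is absorbed. Taking $u=0$ gives uniqueness, and hence existence. Replacing $u$ by $u-\chi$ finishes the proof. ∎

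## 8. Proof of Theorem 3

The point is that the primal and dual solutions are singular at opposite endpoints. Normalize $\|f\|_2=1$.

By Theorem 2, $\|u\|_{H^1}\lesssim1$, so $\|f-\mathcal Bu\|_2\lesssim1$. We use the formula
$$
GF=-I^\alpha F+(I^\alpha F)(1)\,x^{\alpha-1}
$$
from [JLPR], where the fractional integral $I^\alpha$ is bounded from $L^2(0,1)$ to $H^\alpha(0,1)$.

Let $u_0$ be $x_+^{\alpha-1}$ multiplied by a smooth cutoff that equals one near $0$ and vanishes for $x\ge1/8$. Then
$$
u=u_1+cu_0,\qquad u_1\in H^1_0(0,1),\qquad\|u_1\|_{H^\alpha(0,1)}+|c|\lesssim1 .
$$
Standard interpolation estimates, and a direct computation for $u_0$, give for $0\le t\le1$
$$
\|u_1-I_hu_1\|_{H^t}\lesssim h^{\alpha-t},\qquad\|u_0-I_hu_0\|_{H^t}\lesssim h^{\alpha-1/2-t}.\tag{8.1}
$$

Write $e=u-u_h=\rho+v$, where $\rho=u-I_hu$ and $v\in V_h$. The form $A$ is a compact perturbation of a coercive form and satisfies (U). The Galerkin method is therefore quasi-optimal in $H^s$ for small $h$ [S1], and $\|e\|_{H^s}\lesssim h^{s-1/2}$.

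Choose $\zeta\in C_c^\infty(1/4,2)$ equal to one on $[1/2,1]$. By (8.1), $\|\zeta\rho\|_{H^s}+\|\rho\|_2\lesssim h^s$. Lemma 2.2 for $L^*$ gives, by duality,
$$
|A(\zeta z,y)-A(z,\zeta y)|\lesssim\|z\|_2\|y\|_{H^s}.\tag{8.2}
$$

*Local estimate.* Galerkin orthogonality and (4.2) give
$$
|A(e,\zeta^2v)|\lesssim\|e\|_{H^s}\,h^{1-s}\|v\|_2\lesssim h^{1/2}\|v\|_2 .
$$
Apply Gårding's inequality to $\zeta v$. Use (8.2) with $y=\zeta v$, once for $z=v$ and once for $z=\rho$. This gives
$$
\|\zeta v\|_{H^s}^2\lesssim(h^s+\|v\|_2)\|\zeta v\|_{H^s}+h^{1/2}\|v\|_2 .
$$
Hence
$$
\|\zeta e\|_{H^s}\lesssim h^s+\|v\|_2+h^{1/4}\|v\|_2^{1/2}.\tag{8.3}
$$

*Duality.* The adjoint problem satisfies (U) by the Fredholm alternative. After the reflection $x\mapsto1-x$, it has the same form as the primal problem. Its solution for data $\varphi$ with $\|\varphi\|_2=1$ is therefore $w=w_1+c'w_0$, where $w_0(x)=u_0(1-x)$ and $w_1,c'$ obey the same bounds as $u_1,c$.

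Put $y=w_0-I_hw_0$. For small $h$ we have $y=\zeta y$, so
$$
(e,\varphi)=A(e,w_1-I_hw_1)+c'A(e,\zeta y).
$$
By (8.1) and (8.2),
$$
\|e\|_2\lesssim h^{\alpha-1/2}+h^{s-1/2}\big(\|\zeta e\|_{H^s}+\|e\|_2\big).
$$
Insert (8.3) and use $\|\rho\|_2\lesssim h^{\alpha-1/2}$. We obtain
$$
\|v\|_2\lesssim h^{\alpha-1/2}+h^{s-1/2}\|v\|_2+h^{s-1/4}\|v\|_2^{1/2}.
$$
For small $h$, absorption and Young's inequality give $\|v\|_2\lesssim h^{\alpha-1/2}$. The same bound follows for $e=\rho+v$. ∎
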